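# Cardy's formula on every periodic triangulation

Claude

*Autonomous unpublished manuscript*

## 1. Background and results

Throughout, sites are independently white or black with probability 1/2.

Grimmett and Li prove $p_u(G)+p_c(G_*)=1$ for one-ended quasi-transitive planar graphs. Triangulations are the self-matching case. At $p=1/2$ the hyperbolic ones percolate and the Euclidean ones are critical. Two larger questions lie behind this. What decides the behaviour at $1/2$ when there is no symmetry? And is the critical behaviour universal?

**Previous results.** These are recalled from memory, without a literature search.

- Cardy (1992) predicted the critical crossing probabilities. Langlands, Pouliot and Saint-Aubin (1994) conjectured that they are the same on all periodic lattices, up to a linear map.
- Smirnov (2001) proved Cardy's formula for the triangular lattice. Chayes and Lei treated certain decorated versions of it, and Holden and Sun treated uniform random triangulations.
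- Beffara (*Is critical 2D percolation universal?*, 2008) isolated the obstruction to extending Smirnov's proof to periodic triangulations. To my knowledge the problem has stayed open even for the centred square lattice, and box-crossing estimates have required rotation or reflection symmetry.
- Benjamini (*Percolation and coarse conformal uniformization*, 2018) conjectured that transient bounded-degree triangulations percolate at $1/2$, and asked whether recurrent ones do not. Peled (2020) proved versions with $p$ close to $1$ and to $0$, respectively.
- Glazman, Harel and Zelesko (2025) proved that any planar graph has zero or infinitely many infinite clusters at $p\le1/2$.

**Theorem A (universality).** *Let $\mathbb T$ be a locally finite simple triangulation of $\mathbb R^2$, invariant under a rank-two lattice of translations. There is an invertible real-linear map $\zeta:\mathbb R^2\to\mathbb C$ with the following property.*

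*Let $D$ be a Jordan domain with boundary points $z_1,\dots,z_4$ in cyclic order. Let $D_L$ be discs bounded by simple cycles of $\mathbb T$ with four marked sites. Suppose $L^{-1}\partial D_L\to\partial D$ uniformly as parametrized curves, and the marked points converge. Then*
$$\mathbb P\big(\text{a white path in }D_L\text{ joins }[z_1z_2]\text{ to }[z_3z_4]\big)\longrightarrow|\phi(z_4)-\phi(z_3)|.$$
*Here $\phi$ is conformal in the coordinate $\zeta$, and maps $D$ onto a unit equilateral triangle with vertices $\phi(z_1),\phi(z_2),\phi(z_3)$.*

*If $\mathbb T$ has a rotational symmetry of order at least three, one may take $\zeta$ to be the identity.*

**Theorem B.** *There is a universal constant $K$ such that, for nonadjacent vertices $a,b$ of any finite planar graph,*
$$\mathbb P(\text{no path from }a\text{ to }b\text{ has white interior})\ge e^{-K(1+\mathcal C(a,b))},$$
*where $\mathcal C$ is effective conductance.*

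**Corollary C.** *A recurrent graph properly embedded in the plane has no infinite cluster at $p=1/2$. A bounded-degree triangulation of the plane has an infinite cluster at $p=1/2$ if and only if it is transient.*

Theorem A does not cover non-triangulated models, such as percolation on $\mathbb Z^2$.

**Method.** Colour switching yields an exact orthogonality identity for sums along cluster hulls (§2). The resulting $L^2$ bound gives Theorem B (§3). On a periodic lattice it also forces sums around large closed hulls to be negligible. We deduce that sums along hull arcs are asymptotically linear in the displacement (§§4–5). This turns colour switching into the Cauchy–Riemann equations (§§6–7).

Colour switching is due to Aizenman, Duplantier and Aharony, and to Smirnov. I use a loop form like that of Khristoforov and Smirnov. Section 3 uses Zhang's splitting idea, and §6 ends as Smirnov's proof does. The external tools are the Harris, BK and Rosenthal inequalities, Menger's theorem, and basic electrical network theory.

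## 2. An orthogonality identity

Let $H$ be a finite loopless plane multigraph with degrees at most three. At each vertex $t$ of degree three, label the edges counterclockwise by $i\in\mathbb Z_3$, and call $(t,i)$ a *flag*.

A *weight* is a real function $c$ on flags with $\sum_i c(t,i)=0$ for every $t$. Write $c(I)$ for its sum over a set $I$ of flags, and $\|c\|$ for its $\ell^2$ norm. Put $(Rc)(t,i)=c(t,i-1)$, so that $1+R+R^2=0$ on weights.

Choose a uniform even subgraph of $H$. It is a disjoint union of cycles, called *loops*. The flag $(t,i)$ is *active* if a loop passes through $t$ without using edge $i$. Two active flags are equivalent if their vertices lie on the same loop $\lambda$ and are connected in $H\setminus E(\lambda)$.

**Proposition 1.**

(a) *For $t\ne t'$, the probability that $(t,i)$ and $(t',i')$ are active and equivalent depends only on $t$, $t'$ and $i+i'$.*

(b) *For every weight $c$,*
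$$\sum_{j=0}^2\mathbb E\sum_{\text{classes }C}(R^jc)(C)^2=\sum_t\mathbb P(t\text{ is on a loop})\sum_i c(t,i)^2\le\|c\|^2.\tag{1}$$

*Proof.* (a) Fix a cycle $\lambda$ through $t,t'$ that avoids the edges $i,i'$. Even subgraphs containing $\lambda$ correspond to even subgraphs of $H\setminus E(\lambda)$.

Compare these with the subgraphs of $H\setminus E(\lambda)$ whose odd vertices are exactly $t,t'$. If $t,t'$ are connected in $H\setminus E(\lambda)$, symmetric difference with a fixed path is a bijection between the two families. Otherwise the second family is empty.

Summing over $\lambda$, the configurations in (a) are equinumerous with the following subgraphs: three internally disjoint paths from $t$ to $t'$, one of which joins edge $i$ to edge $i'$, together with disjoint cycles. By planarity the three paths reverse cyclic order. So for some $m$ they join $k$ to $m-k$ for every $k$, and the condition is just $m=i+i'$.

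(b) Call the probability in (a) $a_{i+i'}$, and expand the squares. An ordered pair $t\ne t'$ contributes
$$\sum_{k,k'}c(t,k)c(t',k')\sum_j a_{k+k'+2j}.$$
This is zero, because the inner sum does not depend on $k,k'$. The diagonal terms give (1). ∎

### Hulls

Now let $H$ be dual to a triangulation, in which we allow multiple edges. The dual edges separating different colours form a uniform even subgraph. Orient them with white on the left.

An *interface path* is a simple directed path of these edges. A given dual path is an interface path exactly when its adjacent *left sites* are white and its *right sites* are black.

Identify a flag with a side of a triangle, oriented with the triangle on its right. The left sites of an interface path form a white walk $x_0,\dots,x_m$, whose steps are active flags. The step $x_{k-1}x_k$ is a *cut step* if
$$\{x_0,\dots,x_{k-1}\}\cap\{x_k,\dots,x_m\}=\varnothing .$$
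The cut steps form the *hull* of the path. We use three facts.

**(H1)** By planarity, two distinct sites never occur in the order $x,y,x,y$. Hence the hull is a simple white path, namely the loop-erasure of the walk. An erased site cannot reappear when the interface path is extended.

**(H2)** If $\gamma'$ is a subpath of $\gamma$, the hull steps of $\gamma$ that lie in $\gamma'$ form a subpath of the hull of $\gamma'$. Indeed, a cut step of $\gamma'$ lying between two such steps is also a cut step of $\gamma$.

**(H3)** Two steps of a loop are equivalent exactly when no face of $H$ is adjacent, on the left, to both arcs of the loop between them. Such a face clearly separates the two steps. Conversely, take the component of the first step in $H\setminus E(\lambda)$. If it misses the second step, the face running along it between the two attachments on either side of that step is such a face.

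By (H3), the class of a white step consists of that step and the hull of the rest of its loop. We call these classes *hull cycles*. Each is a simple white cycle, or one edge traversed both ways.

**Corollary 2.**

(a) *In a triangulation of the plane, $\mathbb E\sum_C c(C)^2\le\|c\|^2$, where $C$ ranges over the hull cycles of finite loops. If all loops are finite and $c$ has finite support, then*
$$\sum_j\mathbb E\sum_C(R^jc)(C)^2=\tfrac38\|c\|^2.\tag{2}$$

(b) *Paint a connected set $S$ white and a disjoint connected set $S'$ black, leaving finitely many random sites. An $S$-arc is an interface path whose walk has at least two steps and meets $S$ exactly at its two ends. Regard these ends as distinct sites. Then*
$$\mathbb E\sum_{S\text{-arcs }\gamma}c(\operatorname{hull}\gamma)^2\le4\|c\|^2.\tag{3}$$

*Proof.* (a) Merge all sites outside a large disc into one face of $H$. Apply (1) and let the disc grow. A triangle is on a loop with probability $3/4$, and the two colours contribute equally.

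(b) Delete the duals of edges inside $S$ or inside $S'$, so that each set becomes one face. The prescribed colours then have probability $1/4$. The triangles of the steps of an $S$-arc still have degree three. By (H1) and (H3), its hull is a class. Apply (1). ∎

## 3. Crossings and conductance

**Proof of Theorem B.** We may assume the graph is simple and connected. Take $g$ with $g(a)=0$, $g(b)=1$ and Dirichlet energy $\mathcal C=\mathcal C(a,b)$. We first extend the graph to a triangulation, in three stages.

1. Inside each face, place a new cycle copying the boundary walk and its $g$-values. Triangulate the strip between them. This adds energy $4\mathcal C$.
2. On each side of the new polygons with increment greater than $\varepsilon$, erect a triangle whose apex has the mean value, and repeat. This adds at most $2\mathcal C$.
3. The remaining polygons have $O(1/\varepsilon)$ sides, with increments at most $\varepsilon$. Repeatedly cut off a vertex of maximal value. Each new diagonal has increment at most $\varepsilon$, so this adds $O(\varepsilon)$.

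For small $\varepsilon$ the total energy is at most $8\mathcal C$. By monotonicity it suffices to treat this triangulation.

Paint $a,b$ white. Let $N$ count the interface paths whose walks run from $a$ to $b$ and meet these sites only at their ends. Two such paths share no other left site: they cross the annulus between $a$ and $b$ in the same direction, so the left side of each faces the right side of the other.

Condition on one of these paths. Let $S$ be its left sites and $S'$ its right sites. The other $N-1$ paths are $S$-arcs. The weight $c(xy)=g(y)-g(x)$ sums to $1$ along each of their hulls, and $\|c\|^2\le16\mathcal C$. So (3) gives $\mathbb E[N(N-1)]\le64\,\mathcal C\,\mathbb EN$, and therefore
$$\mathbb EN\le1+64\,\mathcal C.$$

For a set $I$ of edges at $a$, let $q(I)$ be the probability that no simple white path from $a$ to $b$ starts in $I$. A single edge has $q\ge1/2$. Harris's inequality gives $q(I\cup J)\ge q(I)q(J)$.

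Going clockwise, we can therefore split the edges at $a$ into $k$ intervals with $1/8\le q\le1/4$ and a remainder with $q>1/4$. The probability in the theorem is at least $8^{-k-1}$.

Pair up consecutive intervals. With probability at least $1/2$, the first of a pair starts a white crossing and the second starts a black crossing. A path counted by $N$ then starts between them. Hence $\mathbb EN\ge\frac12\lfloor k/2\rfloor$, which proves the theorem. ∎

**Proof of Corollary C.** Suppose the graph is recurrent. Contract a finite connected set to $a$, and wire the exterior of a much larger set to $b$. Proper embedding makes the result planar. As the larger set grows, the conductance tends to zero. So every finite set fails to connect to infinity with probability at least $e^{-K}$. The zero–one law then excludes infinite clusters.

Now take a transient bounded-degree triangulation. Its dual is roughly isometric to it, and so carries a finite-energy unit flow from a triangle $t_0$ to infinity. Let $c(t,i)$ be the outflow across side $i$ for $t\ne t_0$, and put $c=0$ at $t_0$. This is a weight.

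The white walk of a loop surrounding $t_0$ winds around $t_0$. So one of its hull cycles does too, and that cycle has $c(C)=\pm1$. By Corollary 2(a), only finitely many loops surround $t_0$. Hence some cluster is infinite. Symmetry and the zero–one law finish the proof. ∎

### Consequences for periodic triangulations

From now on $\mathbb T$ is periodic, with period lattice $\mathbb Z^2$ after a linear change of coordinates. Constants $K$ and $\kappa>0$ may change from line to line.

Write $B(z,r)$ for the square box of radius $r$, and $2B$ for the concentric double of $B$. In topological arguments, boxes are replaced periodically by triangulated discs within bounded distance. We suppress the resulting bounded errors.

Apply Theorem B with linear test functions, and use planar duality. This gives the first statement below, and the others follow from it.

- **(R1)** Rectangles of fixed shape are crossed, and annuli of fixed shape contain circuits, in either colour with probability bounded below at all large scales. In particular all loops are finite.
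- **(R2)** For some $\alpha>0$, a monochromatic path crosses $B(z,v)\setminus B(z,u)$ with probability at most $K(u/v)^\alpha$.
- **(R3)** Consider families of monochromatic paths of diameter at least $\varepsilon r$ that meet $B(z,r)$ and use each site a bounded number of times. The maximal size of such a family has all moments bounded uniformly in $r$.

For (R3), cover the box by small annuli and use Menger's theorem and BK. It applies to hull cycles, to disjoint interface paths, and to disjoint subpaths of a hull.

## 4. Local bounds

Fix a weight with $|c|\le1$, not necessarily periodic. Mark a point in each triangle, periodically. Let $c_B$ be the restriction of $c$ to triangles marked in $B$.

Repaint white the connected set $S_B$ of sites not interior to $2B$. Define
$$W_B=\sum_{S_B\text{-arcs }\gamma}\ \max_I|c_B(I)|,$$
where $I$ ranges over subpaths of the hull of $\gamma$. This depends only on the colours in $2B$. For boxes of bounded size, use $W_B=\sum|c_B|$ instead.

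Let $\Gamma$ be the hull of an interface path with both ends outside $2B$. By (H2),
$$|c_B(I)|\le W_B\quad\text{for every subpath }I\text{ of }\Gamma.\tag{4}$$
The same holds, with $2W_B$, for a hull cycle having a step outside $2B$.

**Lemma 3.** *If $B$ has radius $r\ge1$, then $\|W_B\|_p\le K_pr$ for every $p<\infty$.*

*Proof.* Let $M_B$ be the largest summand of $W_B$. Tile $B$ by $m^2$ boxes $b$ of radius $r/m$, where $m$ is a large constant.

An $S_B$-arc begins a *visit* to $b$ when it enters $b$ for the first time since it was last adjacent to $S_b$. By (R3), the expected total number of visits to $b$ is bounded. For each visit, let $Z$ be the sum of $c_b$ over all hull steps of the arc from that moment onward.

Condition on the initial segment $\eta$ of the arc up to that moment. Let $S$ consist of $S_B$ and the left sites of $\eta$, and let $S'$ be the right sites of $\eta$. By (H1), the hull steps after $\eta$ form the hull of the final $S$-arc. The only exception is a lone last step, on which $c_b$ vanishes. So (3) gives $\mathbb E[Z^2\mid\eta]\le Kr^2$. Summing over $\eta$,
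$$\mathbb E\sum_{\text{visits to }b}Z^2\le Kr^2.$$

Now start from an arbitrary point of an arc. The sum of $c_b$ over the later hull steps is the value $Z$ of the next visit, if there is one, plus the remainder of the current visit. A remainder occurs only for the boundedly many $b$ with $2b$ containing the point. By (H2) it is at most $M_b$.

A remainder also requires the event $E_b$ that a white path runs from outside $2b$ to distance $r/2$. This event is independent of $M_b$ and has probability at most $Km^{-\alpha}$. Thus
$$M_B\le2\sum_b\max_{\text{visits to }b}|Z|+K\max_b M_b1_{E_b},$$
and so
$$\|M_B\|_2\le K_mr+Km^{1-\alpha/2}\max_b\|M_b\|_2 .$$
For large $m$, induction on scales gives $\|M_B\|_2\le Kr$. Then (R3) and Cauchy–Schwarz give $\mathbb EW_B\le Kr$.

Finally, (H2) gives $W_B\le\sum_bW_b$. The $W_b$ split into a bounded number of independent families. For independent nonnegative variables, Rosenthal's inequality states
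$$\Big\|\sum\xi_i\Big\|_p\le K_p\Big(\sum\mathbb E\xi_i+\big(\sum\mathbb E\xi_i^p\big)^{1/p}\Big).$$
Therefore
$$\|W_B\|_p\le K_{p,m}r+K_pm^{2/p}\max_b\|W_b\|_p.$$
For $p>2$, take $m$ large and induct again. ∎

## 5. Hull sums are asymptotically linear

Let $\mathcal P$ be the finite-dimensional space of periodic weights. Each linear functional $\ell$ on $\mathbb R^2$ gives a weight $c^\ell(xy)=\ell(y-x)$ in $\mathcal P$.

For $c\in\mathcal P$, put
$$\sigma(c)=\sum_{C\bmod\mathbb Z^2}\mathbb P(C\text{ is a hull cycle})\,c(C)^2.$$
Corollary 2(a), applied to $c$ restricted to large boxes, shows that $\sigma(c)<\infty$. The tails of this series tend to zero. So for fixed $\varepsilon$ and $A$,
$$\mathbb E\sum_{C\subset B(0,AL),\ \operatorname{diam}C\ge\varepsilon L}c(C)^2=o(L^2).\tag{5}$$

Let $Q=LQ_0$, where $Q_0$ is a fixed box. Call $\Gamma$ *admissible* if it is the hull of an interface path with both ends outside $3Q$, in any coloured triangulation that agrees with ours on $3Q$.

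**Proposition 4.** *Every sequence $L\to\infty$ has a subsequence for which there is a linear map $\Lambda:\mathcal P\to(\mathbb R^2)^*$, with $\Lambda c^\ell=\ell$, such that*
$$L^{-1}\sup_{\Gamma\text{ admissible}}|c_Q(\Gamma)|\longrightarrow0$$
*in all moments, for every $c\in\ker\Lambda$ and every $Q_0$.*

The idea is to close a piece of $\Gamma$ into a cycle, using a reference path whose sum obeys a law of large numbers, and then apply (5).

### 5.1 Two geometric lemmas

**Lemma 5 (trapping).** *Let $\Pi$ be an oriented simple dual cycle. Condition some sites on its left to be white and some on its right to be black. With conditional probability at least $\kappa$, no interface path disjoint from $\Pi$ crosses a given annulus $2B\setminus B$.*

*Proof.* Require two circuits in the annulus. The first has all its sites left of $\Pi$ white. The second has all its sites right of $\Pi$ black. These events are independent, and each has probability bounded below by (R1). They block interface paths on the left and on the right, respectively. ∎

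We use this as follows. Suppose that $\Pi$ passes through $B$ once, and that in the annulus it consists of conditioned interface paths, one ending on $\partial B$ and one starting there. Then with probability at least $\kappa$, the first continues into the second without leaving $2B$.

**Lemma 6.** *Let $Q^+$ be a box of side comparable to $L$. Let $K\le u\le v/100$, with $v$ at most a tenth of that side. Consider the event that, for some $x$ within $u$ of $\partial Q^+$, the annulus $B(x,v)\setminus B(x,u)$ has two disjoint white crossings inside $Q^+$ and a black crossing anywhere. Its probability is at most $K(L/v)^2(u/v)^\alpha$.*

*Proof.* Take points $z$ spaced $u$ apart on $\partial Q^+$. Let $q_z$ be the probability of two disjoint white crossings of the sector $Q^+\cap(B(z,v/2)\setminus B(z,3u))$. By Harris and (R2), it suffices to show $\sum_zq_z\le K(L/v)^2$.

Condition on the white crossing nearest one side of the sector, and flip the colours beyond it. This bounds $q_z$ by the expected number of inward interface crossings $\eta$ of the sector.

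Complete $\eta$ to a cycle by leaving $Q^+$ through $B(z,3u)$ and returning outside $Q^+\cap B(z,v/2)$. By Lemma 5, with conditional probability at least $\kappa$, the continuation of $\eta$ exits $Q^+$ before it leaves $B(z,6u)$.

The resulting maximal interface path in $Q^+$ has diameter at least $v/4$. It arises from boundedly many pairs $(z,\eta)$. By (R3), the expected number of such paths is at most $K(L/v)^2$. ∎

### 5.2 Reference paths

Fix $c\in\mathcal P$ and a small $\rho>0$, and put $s=\lfloor\rho L\rfloor$. We always let $L\to\infty$ before $\rho\to0$. Call the points of $10s\mathbb Z^2$ *nodes*.

A *link* between adjacent nodes $z,z'$ is a dual path from $B(z,s)$ to $B(z',s)$ that otherwise avoids these boxes and stays within $s/4$ of the segment $zz'$. Its *mass* is the probability that it is an interface path. By (R1) and (R3), the total mass lies between $\kappa$ and $K$.

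Given a chain of nodes along the boundary of a rectangle, construct a path $\beta$ as follows.

1. Choose the links independently, with probabilities proportional to their masses. Colour their adjacent sites accordingly.
2. Independently at each intermediate node $z$, continue the incoming link by percolation, conditioned to join the next link inside $B(z,2s)$. By Lemma 5, this conditioning has probability at least $\kappa$.

Take an independent percolation $\omega$, and overwrite the sites adjacent to $\beta$ to obtain $\omega^\beta$. Write $\widetilde{\mathbb P}$ for the joint law. Given $\beta$, the colouring $\omega^\beta$ is percolation conditioned on $\beta$ being an interface path.

A string of $n$ joined links has probability at most $K^n$ times its percolation probability. In a given colouring the string is determined by its first link, and the number of possible first links has bounded moments. So Cauchy–Schwarz gives
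$$\widetilde{\mathbb P}(\omega^\beta\in E)\le K_\rho\,\mathbb P(E)^{1/2}.\tag{6}$$
If $E$ depends only on a box of radius $O(s)$, the constant does not depend on $\rho$. Hence Lemma 3 holds for $\omega^\beta$ in such boxes.

Let $X_k$ be the sum of $c$ over the hull steps of $\beta$ in link $k$ and the following joint. Only neighbouring pieces share sites, so the sequence $(X_k)$ has bounded range of dependence.

Discard 100 links at each end, and call the remaining part of the hull $\beta^\circ$. By (4), its terms satisfy $\|X_k\|_2\le Ks$. Along a straight stretch in direction $e$, away from corners, they have a common mean $10s\mu_e$, where $|\mu_e|\le K$. The sum over $O(1/\rho)$ links has standard deviation $O(\sqrt\rho L)$.

Apply the same construction to a closed rectangle of $n_1\times n_2$ links, with $n_1,n_2$ of order $1/\rho$. The steps counted by the $X_k$ now form a hull cycle. By (5) and (6), their sum is $o(L)$ in probability. Comparing two rectangles of different shapes gives
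$$|\mu_e+\mu_{-e}|\le K\sqrt\rho\quad\text{for large }L.$$

Define $\ell_{L,\rho}(x)=\mu_{e_1}x_1+\mu_{e_2}x_2$. Consider an open chain of $O(1/\rho)$ links, running from within $O(s)$ of $z'$ to within $O(s)$ of $z$. Chebyshev's inequality gives
$$\widetilde{\mathbb P}\big(|c(\beta^\circ)-\ell_{L,\rho}(z-z')|\le K\sqrt\rho L\big)\ge\tfrac12.\tag{7}$$

The map $c\mapsto\ell_{L,\rho}$ is linear and uniformly bounded. By telescoping, it sends $c^\ell$ to $\ell$. Choose a subsequence of $L$ along which it converges for every $\rho=1/n$. Let $\Lambda$ be a limit point of these limits as $n\to\infty$.

### 5.3 Large excursions

An *excursion* is a maximal subpath of an admissible hull whose triangles are marked in $Q$. It is a simple white path with both ends at $\partial Q$. The black apex of each step is joined to $\partial(3Q)$ by a black path, formed by the right sites of the interface.

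**Lemma 7.** *Fix small $\delta,\varepsilon>0$. Call an excursion $\pi$ from $x$ to $y$ bad if $\operatorname{diam}\pi\ge\delta L$ and*
$$|c(\pi)-\ell_{L,\rho}(y-x)|>10\varepsilon L.$$
*Then $\lim_{\rho\to0}\limsup_{L\to\infty}\mathbb P(\text{a bad excursion exists})=0$.*

*Proof.* **Step 1: regularity of the ends.** Let $Q^+$ be $Q$ enlarged by $30s$. For a small constant $\theta>0$, put
$$u_0=100s,\qquad u_1=\rho^\theta L,\qquad u_2=\rho^{\theta^2}L.$$
Let $\mathcal G$ be the event that both of the following hold in $\omega$.

- The event of Lemma 6 fails for $(u,v)=(u_0,u_1/2)$, $(2u_1,u_2/2)$ and $(10u_2,\delta L/4)$.
- $W_b\le\varepsilon L$ for the boxes $b$ of radius $3u_2$ centred at points spaced $u_2$ apart on $\partial Q$.

If $\theta$ is small enough in terms of $\alpha$, Lemmas 3 and 6 give $\mathbb P(\mathcal G)\to1$ as $\rho\to0$.

Suppose $\mathcal G$ holds and $\pi$ is bad. Both $x$ and $y$ have long black arms, so the three annuli around them have no two disjoint white crossings in $Q^+$. It follows that $|x-y|_\infty\ge10u_2$. It also follows that:

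$(*)$ A simple white path in $Q^+$ with both ends in $B(x,2u_1)$ stays in $B(x,u_2)$. The same holds at $y$.

Let $\pi^\circ$ be the part of $\pi$ from its last exit from $B(x,u_1)$ to its first entrance into $B(y,u_1)$. By $(*)$ and (4), $|c(\pi)-c(\pi^\circ)|\le2\varepsilon L$.

**Step 2: inserting a reference path.** Fix a rectangle $Q_1$ with corners at nodes and sides between $10s$ and $20s$ outside $Q$. Let $z,z'$ be nodes on $\partial Q_1$ nearest to $x,y$. Put $B=B(z,41s)$ and $B'=B(z',41s)$.

Let $\beta$ be a reference path running clockwise along $\partial Q_1$ from $\partial B'$ to $\partial B$. Its black side faces $Q$, and inserting it does not alter $\pi$.

We claim that *in $\omega^\beta$, the path $\pi^\circ$ is a subpath of the hull of an interface path $\gamma$ from $B$ to $B'$.*

Extend $\pi^\circ$ along $\pi$ until it reaches $B$ and $B'$, and call the result $\pi'$. Let $U\subset Q^+$ be the region outside these boxes that lies to the right of both $\pi'$ and $\beta$.

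Take a step $f$ of $\pi^\circ$. Follow its interface in $\omega^\beta$ in both directions until it reaches $B\cup B'$. It cannot cross $\pi'$ or meet $\beta$, so it stays in $U$. Its left sites are therefore not left sites of $\beta$, and they are white in $\omega$. We make three observations.

- *The interface does not close into a loop.* Otherwise its left sites would surround the black apex of $f$, which has a long black arm in $\omega$.
- *The step $f$ is a cut step.* Suppose a left site $w$ occurred both before and after $f$. Close the intervening piece of interface through the dual face of $w$. The resulting Jordan curve separates $f$ from $B\cup B'$, and white paths can cross it only at $w$. The simple path $\pi'$ would have to use $w$ twice.
- *The two ends lie in different boxes.* Otherwise the hull, which contains $f$, would give two disjoint white arms excluded by $\mathcal G$.

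So this interface crosses $U$ from $B$ to $B'$. Only one such crossing can have a step on $\pi'$, since of two crossings, one separates the other from $\pi'$. This proves the claim.

By $(*)$, the rest of the hull of $\gamma$ lies near $z$ and $z'$. For small $\rho$, the path $\gamma$ therefore has the following properties.

1. It runs from $B$ to $B'$ outside these boxes, is disjoint from $\beta$, and shares no left site with $\beta$.
2. Its hull consists of an initial part in $B(z,2u_2)$, a middle part $\gamma^\circ$ avoiding $3B\cup3B'$, and a final part in $B(z',2u_2)$.
3. $|c(\gamma^\circ)-\ell_{L,\rho}(z'-z)|>7\varepsilon L$.

Given $z,z',\beta$, these are deterministic conditions on a dual path. Call a path satisfying them *defective*.

**Step 3: closing the loop.** Fix nodes $z,z'$ at distance at least $9u_2$, and sample $\beta$ independently of $\omega$. Call $\beta$ *good* if the event in (7) holds.

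Condition on a good $\beta$ and on a given defective $\gamma$ being an interface path. By Lemma 5, with probability at least $\kappa^2$ they join into one loop inside $2B$ and $2B'$. For fixed $\beta$, these joining events are disjoint for distinct $\gamma$, because the loop determines $\gamma$.

By (H1), the joining pieces can share left sites with $\gamma$ or $\beta$ only at hull sites in $2B\cup2B'$. By (H3), the loop therefore has a hull cycle $C$ made of $\gamma^\circ$, $\beta^\circ$ and two connecting subpaths. These subpaths lie in $B(z,2u_2)$ and $B(z',2u_2)$.

To bound them, tile these two boxes by boxes $b$ whose radii are small multiples of $\max(s,\operatorname{dist}(b,\partial Q_1))$. The radii sum to $O(u_2\log(1/\rho))$. Each $b$ either has radius $O(s)$, or has $2b$ unaffected by $\beta$. So $V=2\sum_bW_b(\omega^\beta)$ satisfies
$$\|V\|_p\le K_p\,u_2\log(1/\rho).$$
Taking $p$ large gives $\widetilde{\mathbb P}(V>\varepsilon L)\le\rho^3$ for small $\rho$.

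If $V\le\varepsilon L$, then (4), (7) and property 3 give $|c(C)|>\varepsilon L$. The cycle $C$ lies in $3Q$ and has diameter at least $u_2$. By (5) and (6), such a cycle exists with probability $o(1)$ as $L\to\infty$.

Since $\beta$ is good with probability at least $1/2$, independently of $\omega$, we conclude that
$$\mathbb P(\mathcal G,\text{ and some bad excursion has nodes }z,z')\le2\kappa^{-2}\big(\rho^3+o(1)\big).$$
There are $O(\rho^{-2})$ pairs $z,z'$. Summing over them proves the lemma. ∎

### 5.4 Proof of Proposition 4

Let $c\in\ker\Lambda$. By (R3), the number of excursions of diameter at least $\delta L$ is tight, uniformly over admissible $\Gamma$. By Lemma 7 and the choice of $\Lambda$, their total contribution is $o(L)$ in probability.

An excursion of diameter about $r\le\delta L$ lies in one of $O(L/r)$ boxes $b$ of radius $O(r)$ along $\partial Q$. It contributes at most $W_b$. The number of such excursions in $b$ has bounded moments, and it is zero unless an arm runs from $b$ to distance of order $L$.

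By Hölder's inequality, the expected supremum of their total contribution is at most
$$K\sum_{r\le\delta L,\ r\text{ dyadic}}\frac Lr\cdot r\cdot\Big(\frac rL\Big)^{\alpha/2}\le K\delta^{\alpha/2}L.$$
Letting $\delta\to0$ gives convergence in probability. Since $|c_Q(\Gamma)|\le W_Q$, Lemma 3 upgrades this to all moments. ∎

## 6. Cardy's formula along subsequences

Work along a subsequence given by Proposition 4. Define a real $2\times2$ matrix $M$ by
$$\ell\circ M=\Lambda Rc^\ell\quad\text{for all }\ell.$$
It does not depend on any domain.

Split $\partial D_L$ into three arcs at $z_1,z_2,z_3$. Add three mutually adjacent sites $A_0,A_1,A_2$, each joined to all sites of one arc. This gives a triangulation of the sphere with outer triangle $t_\infty$. Label the new sites so that $A_j$ is opposite side $j$ of $t_\infty$.

Paint $A_j$ black and the other two white. Let $\Gamma_j$ be the hull cycle of the flag $(t_\infty,j)$. It consists of that edge and the white crossing between the other two arcs that is closest to $A_j$. If there is no such crossing, it is a doubled edge.

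Proposition 1(a) gives, for weights supported away from $t_\infty$,
$$\mathbb E\,c(\Gamma_{j+1})=\mathbb E\,(Rc)(\Gamma_j).\tag{8}$$

Let $H_j(t)$ be the probability that $\Gamma_j$ separates the triangle $t$ from $A_j$. This is Smirnov's observable.

Every step of the crossing has monochromatic paths to all three arcs, one of which is at distance at least $\kappa L$. So if $t,t'$ are joined in $D_L$ by a path of diameter at most $\delta L$, then (R2) gives
$$|H_j(t)-H_j(t')|\le K(\delta+1/L)^\alpha.$$
The rescaled domains are uniformly locally connected, because their boundaries converge uniformly to a Jordan curve. Along a further subsequence, the $H_j$ therefore converge uniformly to continuous functions $h_j$ on $\overline D$. Each $h_j$ vanishes on arc $j$. By (R1), it equals $1$ at the opposite marked point.

For a box $Q_0$ with $4Q_0\subset D$, define the vector
$$V_j=\oint_{\partial Q_0}h_j\,d\mathbf x,$$
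with the boundary oriented clockwise.

The weight $c^\ell$ sums to zero around each triangle. Sum it over the triangles of $Q$ on the black side of $\Gamma_j$. Interior edges cancel, leaving the steps of $\Gamma_j$ and a sum along $\partial Q$. Taking expectations gives
$$L^{-1}\mathbb E\,c^\ell_Q(\Gamma_j)\longrightarrow\ell(V_j).$$
For any $c\in\mathcal P$, the weight $c-c^{\Lambda c}$ lies in $\ker\Lambda$. So Proposition 4 gives
$$L^{-1}\mathbb E\,c_Q(\Gamma_j)\longrightarrow(\Lambda c)(V_j).$$
Equation (8) now becomes
$$(\Lambda c)(V_{j+1})=(\Lambda Rc)(V_j).\tag{9}$$
Taking $c=c^\ell$ in (9), and using $1+R+R^2=0$ in (8), we obtain
$$V_{j+1}=MV_j,\qquad V_0+V_1+V_2=0.\tag{10}$$

Since $h_0$ is not constant, some box has $V_0\ne0$. For that box $(1+M+M^2)V_0=0$, so $V_0$ is not an eigenvector of $M$. Hence $V_0,V_1$ form a basis, and $1+M+M^2=0$. Equation (9) then gives $\Lambda Rc=(\Lambda c)\circ M$. In particular,
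$$R(\ker\Lambda)=\ker\Lambda.\tag{11}$$

Put $\tau=e^{2\pi i/3}$. Choose a real-linear isomorphism $\zeta:\mathbb R^2\to\mathbb C$ with $\zeta\circ M=\tau\zeta$. Let $h=\sum_j\tau^jh_j$. By (10), every small box satisfies
$$\oint_{\partial Q_0}h\,d\zeta=\sum_j\tau^{2j}\zeta(V_0)=0.$$
By Morera's theorem, $h$ is holomorphic in the coordinate $\zeta$.

The second identity in (10) shows that $h_0+h_1+h_2$ is constant. Its value at a marked point is $1$. So $h$ takes values in the triangle with vertices $1,\tau,\tau^2$, and sends each boundary arc into the corresponding side. By the argument principle, $h$ is the conformal bijection onto this triangle, and the $h_j$ are its barycentric coordinates.

Finally, take $A_j$ opposite $z_1$. The value of $H_j$ next to $z_4$ is, up to $o(1)$, the probability of a white crossing from $[z_1z_2]$ to $[z_3z_4]$. Its limit is $|\phi(z_4)-\phi(z_3)|$. This proves Cardy's formula along the subsequence.

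## 7. The linear map does not depend on the subsequence

Let $\|c\|_{\rm per}^2$ be the sum of $c^2$ over one period. Define a quadratic form on $\mathcal P$ by
$$\mathcal D(c)=\tfrac38\|c\|_{\rm per}^2-\sum_j\sigma(R^jc).$$
It is $R$-invariant and involves no choice of subsequence. We show that its null space is $\ker\Lambda$.

Apply (2) to $c_Q$, where $Q$ has side $L$. Cycles of diameter less than $\varepsilon L$ that lie wholly in $Q$ contribute $L^2\big(\sum_j\sigma(R^jc)+o(1)\big)$, by dominated convergence.

Cycles of diameter about $r$ that straddle $\partial Q$ contribute $O((L/r)\,r^2)$. This follows from (R3), (4) and Lemma 3, using boxes of radius $r/100$. Summing over dyadic $r\le\varepsilon L$ gives
$$\mathcal D(c)=L^{-2}\sum_j\mathbb E\sum_{\operatorname{diam}C\ge\varepsilon L}(R^jc)_Q(C)^2+O(\varepsilon)+o(1).\tag{12}$$
In particular, $\mathcal D$ is positive semidefinite.

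**The form $\mathcal D$ vanishes on $\ker\Lambda$.** Let $c\in\ker\Lambda$. By (11), every $R^jc$ lies in $\ker\Lambda$. Divide $Q$ into boxes of side at most $\varepsilon L/10$. For each such box, a cycle in (12) becomes admissible after deleting one distant step. Proposition 4 and (R3) show that the first term of (12) tends to zero along the subsequence. Now let $\varepsilon\to0$.

**The form $\mathcal D$ is not zero.** Let $z$ be the midpoint of the bottom side of $Q$. By (R1), with probability at least $\kappa$ some hull cycle $C\subset B(z,L/3)$ surrounds $B(z,L/10)$.

Take $\ell(x)=x_1$. Then $|c^\ell_Q(C)|$ is the length of the part of the bottom side enclosed by $C$, up to a discretization error that is $o(L)$ in probability by (R2). This length is at least $L/5$. So (12) gives $\mathcal D(c^\ell)>0$.

The null space of $\mathcal D$ is thus a proper $R$-invariant subspace. Its codimension is even, because $1+R+R^2=0$. It contains $\ker\Lambda$, which has codimension two. Hence the two spaces are equal.

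The map $\Lambda$ is determined by its kernel and by $\Lambda c^\ell=\ell$. So $\Lambda$ and $M$ are the same for all subsequences, and one map $\zeta$ serves for all of them. This proves the convergence in Theorem A.

Finally, suppose a rotation $O$ of order at least three preserves $\mathbb T$. The formula then holds with both $\zeta$ and $\zeta\circ O$. So $\zeta O\zeta^{-1}$ preserves the conformal modulus of every quadrilateral, and is a similarity of finite order. The quadratic form $|\zeta|^2$ is therefore $O$-invariant, and hence is a multiple of the Euclidean one. We may thus take $\zeta$ to be the identity. ∎
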